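\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{theorem}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BT}{\mathbb T}
\newcommand{\BK}{\mathbb K}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\nid}{\noindent}
\DeclareMathOperator{\trace}{Tr}
\DeclareMathOperator{\lead}{lead}

\begin{document}
\title[Every interval exchange of periodic type has singular spectrum]{Every interval exchange of periodic type has singular spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every interval exchange transformation of periodic type has purely singular spectrum. In fact, its maximal spectral type is carried by a set of Hausdorff dimension less than one. The same holds for the linear flow along an orientable invariant foliation of any pseudo-Anosov map. The proof combines Fourier analysis on a torus of characters with a study of the supports and extremal terms of the lifted action on an abelian cover.
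\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An interval exchange transformation cuts $[0,1)$ into finitely many intervals and rearranges them by translations. These maps are the first return maps of linear flows on translation surfaces, and a good deal is known about their ergodic theory. They are never mixing \cite{Katok}. Almost every irreducible one that is not a rotation is weakly mixing \cite{AF}. Almost every one is rigid, and hence has singular spectrum \cite{Veech2}. For individual maps, the following question is of long standing.

\begin{question}\label{q1}
Can the spectrum of an interval exchange have an absolutely continuous component?
\end{question}

The basic explicit examples are the maps of \emph{periodic type}, which Rauzy induction carries to rescaled copies of themselves. They arise from pseudo-Anosov maps with orientable foliations \cite{Veech1}. They can be weakly mixing \cite{SU}, and they need not be rigid (see \cite{FH}), so the argument for typical maps does not apply to them. Each is coded by a primitive substitution, but this is no obstruction either: the Rudin--Shapiro substitution has a Lebesgue component \cite{Que}.

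The main tool in this setting is the \emph{spectral cocycle} of Bufetov and Solomyak \cite{BS1}. It appears as the Fourier matrix cocycle in the work of Baake and his coauthors \cite{BFGR,BGM}, and is closely related to Forni's twisted cocycle \cite{Forni}. It is a matrix $B(x)$ of trigonometric polynomials, iterated over an automorphism $\sigma$ of a torus $\BT$. If $\lambda$ is the scaling factor, Parseval's identity bounds its top Lyapunov exponent $\chi$ by $\frac12\log\lambda$. Bufetov and Solomyak showed that a strict inequality implies singular spectrum when the substitution matrix has irreducible characteristic polynomial \cite{BS2}. This leads to a second question.

\begin{question}\label{q2}
Is $\chi<\frac12\log\lambda$ for every interval exchange of periodic type?
\end{question}

The inequality has been verified for particular examples and families by estimating $\chi$. These include a family of interval exchanges in \cite{BS2} and classes of two-letter substitutions in \cite{BFGR,RS}. For substitutions of constant length, Berlinkov and Solomyak found a general sufficient condition for singularity \cite{BeS}. To our knowledge, no previous result covers all interval exchanges of periodic type.

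We answer Question \ref{q2} affirmatively, and we settle Question \ref{q1} for periodic type. No assumption is made on the genus, on the characteristic polynomial, or on the conjugates of $\lambda$.

\begin{theorem}\label{thmiet}
Let $T$ be an interval exchange of periodic type. The maximal spectral type of $T$ is carried by a set of Hausdorff dimension less than $1$. In particular, it is singular.
\end{theorem}

\nid There is a companion statement for surfaces.

\begin{theorem}\label{thmflow}
Let $\phi$ be a pseudo-Anosov map with orientable invariant foliations. The maximal spectral type of the linear flow along either foliation is carried by a set of Hausdorff dimension less than $1$.
\end{theorem}

For example, this applies to every square-tiled surface in every direction of quadratic irrational slope. When the stretch factor is not a Pisot number the flow is weakly mixing \cite{Sol}, so its spectrum on functions of mean zero is purely singular continuous.

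Both results follow from the next theorem. Admissible measures are defined in Section \ref{torus}. Haar measure on $\BT$ is one of them.

\begin{theorem}\label{thmlyap}
For an interval exchange of periodic type, $\chi(\kappa)<\frac12\log\lambda$ for every admissible measure $\kappa$.
\end{theorem}

Our proof uses periodicity in an essential way, and does not settle Question \ref{q1} for arbitrary interval exchanges. It also gives no explicit bound for the dimension.

The starting point is Hadari's work on homological actions of mapping classes \cite{Had}. He writes the lift of a free group automorphism to the universal abelian cover as a matrix of Laurent polynomials. He controls the supports of its iterates, which he calls shadows, isolates extremal terms that survive cancellation, and uses Parseval's identity to find a character at which the matrix is large. The matrix $B$ is the matrix of such a lift. We use the same three ingredients to show that its growth at typical characters falls short of the Parseval bound.

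\subsection{Sketch of proof.}
Suppose that $\chi(\kappa)\ge\frac12\log\lambda$, and let $B_n$ denote the iterates of $B$.

\medskip
\nid\textbf{Step 1.} The matrix Riesz products $\lambda^{-n}B_nB_n^*\,d\kappa$ have bounded mass. Our assumption forces a limit of their averages to have a nonzero absolutely continuous part $H\,d\kappa$. The function $H$ satisfies $H=\lambda^{-1}B\,(H\circ\sigma)\,B^*$. Its Fourier support is bounded in the directions contracted by $\lambda$. The proof of this last fact is in the spirit of Forelli's work on quasi-invariant measures \cite{Forelli}.

\medskip
\nid\textbf{Step 2.} Iterating backwards gives a formal series $G$ for which $\trace(HG)$ is a nonzero constant. The supports of $H$ and $G$ are transverse. Counting coefficients, as in the construction of auxiliary polynomials in transcendence theory, we find a polynomial $f\ne0$ such that the support of $fG$ has a gap. Truncating at the gap gives a polynomial matrix $P$ for which $\trace(HP)$ is a nonzero polynomial.

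\medskip
\nid\textbf{Step 3.} We show that no such $P$ exists. Over a field of one-sided series, the itineraries of the discontinuities give a basis in which $B$ permutes the basis vectors up to monomials. This is a combinatorial form of the Morse--Novikov basis of separatrices. It follows that $B$ preserves the size of extremal coefficients, whereas the equation for $H$ multiplies it by $\lambda$. This step is what distinguishes interval exchanges from the Rudin--Shapiro substitution.

\medskip
\nid\textbf{Step 4.} The previous steps prove Theorem \ref{thmlyap}. We pass to spectral measures by bounding twisted ergodic integrals, as in \cite{BS1}, and by a classical large deviation estimate for lacunary sums.

\section{Proof}

\subsection{First reductions}

Let $T$ exchange the half-open intervals $I_1,\ldots,I_d$. For $r\in(0,\infty)^d$, let $h^r$ be the special flow over $T$ whose roof is equal to $r_a$ on $I_a$. The spectral measure $\nu_f$ of an $L^2$ function $f$ is defined by $\langle f\circ h^r_\tau,f\rangle=\int e^{2\pi i\omega\tau}\,d\nu_f(\omega)$.

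\begin{theorem}\label{thmmain}
Let $T$ be of periodic type. There is an $\alpha<1$, depending only on $T$, with the following property. For every $r$, all spectral measures of $h^r$ are carried by a single Borel set of Hausdorff dimension at most $\alpha$.
\end{theorem}

Take $r=(1,\ldots,1)$, and regard a function on $[0,1)$ as a function on the suspension. Its spectral measure for the flow is the periodic lift of its spectral measure for $T$, multiplied by $(\sin\pi\omega/\pi\omega)^2$. So Theorem \ref{thmmain} implies Theorem \ref{thmiet}.

Now let $\phi$ be as in Theorem \ref{thmflow}, marking a fixed point if the surface is a torus. A power of $\phi$ fixes every separatrix. By Veech's construction \cite{Veech1}, the first return map of the flow to a suitable initial segment of a transverse separatrix is of periodic type, and the return time is constant on each exchanged interval. So Theorem \ref{thmmain} also implies Theorem \ref{thmflow}.

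\subsection{Notation and preliminaries}

From now on $T$ is fixed, and $C$ denotes a constant that may change from line to line.

\subsubsection{The substitution}
Let $u(y)\in\{1,\ldots,d\}^{\mathbb N}$ be the forward itinerary of $y$. Periodic type means that for some $\lambda>1$, an iterate of Rauzy induction is the first return map to $[0,1/\lambda)$, and that this map is $y\mapsto T(\lambda y)/\lambda$ with the same labels. The return words define a primitive substitution $\zeta$ with
\begin{equation}\label{selfsim}
u(y/\lambda)=\zeta(u(y)).
\end{equation}

For a word $w$, let $[w]\in\BZ^d$ be its abelianization. Define $M$ by $M[w]=[\zeta(w)]$. Its Perron--Frobenius eigenvalue is $\lambda$, so $|\zeta^n(a)|\asymp\lambda^n$. Let $\delta:\BZ^d\to\BR$ be the linear map whose value on the basis vector $e_a$ is the translation of $T$ on $I_a$. Then $\delta\circ M=\lambda^{-1}\delta$. We evaluate linear maps on words through their abelianizations.

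The \emph{cut points} of $T$ are the $d-1$ endpoints of the intervals $I_a$ that lie in $(0,1)$. The cut points of $T^{-1}$ are defined in the same way from the intervals $T(I_a)$. We use three standard facts about Rauzy induction; see \cite{Yoc}.
\begin{enumerate}
\item[(R1)] $T$ has no periodic points, and the forward orbit of a cut point of $T^{-1}$ contains no cut point of $T$.
\item[(R2)] $\zeta$ is a composition of substitutions that replace one letter $a$ by $ab$ or $ba$, with $b\ne a$, and fix the other letters. In particular $\det M=1$.
\item[(R3)] For each $n$, the intervals $\lambda^{-n}I_a+\delta(p)$ partition $[0,1)$, as $a$ runs over the letters and $p$ runs over the proper prefixes of $\zeta^n(a)$. The empty prefix is included. We call these intervals the \emph{floors} of level $n$. They form the towers over $J_n=[0,\lambda^{-n})$.
\end{enumerate}

\subsubsection{The matrix $B$}
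Let $\BT=\operatorname{Hom}(\BZ^d,S^1)$, written multiplicatively, and let $x^z$ be the value of $x\in\BT$ on $z\in\BZ^d$. Define the automorphism $\sigma$ of $\BT$ by $(\sigma x)^z=x^{Mz}$. To a word $w$ we attach the chain
$$c_w(x)=\sum_{w=pbq}x^{[p]}e_b\in\BC^d,$$
where the sum is over all ways of singling out a letter $b$ of $w$. Let $B_n(x)$ be the matrix whose $a^{th}$ column is $c_{\zeta^n(a)}(x)$, and put $B=B_1$. Directly from the definition,
\begin{equation}\label{chain}
c_{\zeta(w)}(x)=B(x)\,c_w(\sigma x),\qquad B_{m+n}(x)=B_m(x)\,B_n(\sigma^mx).
\end{equation}
The same chain rule holds for any composition of substitutions. So (R2) shows that $\det B$ is a monomial, and $B(x)$ is invertible for every $x$. We use the Hilbert--Schmidt norm on matrices.

\subsubsection{Admissible measures and Fourier series}\label{torus}
Choose a linear map $\ell:\BZ^d\to\BQ(\lambda)$ that is positive on the basis and satisfies $\ell\circ M=\lambda\ell$. Put $\Gamma=\ell(\BZ^d)\subset\BR$, so that $\lambda\Gamma=\Gamma$. Let $\BT_0\subset\BT$ be the annihilator of $\ker\ell$. This is a torus with character group $\Gamma$. We write its characters as $t\mapsto t^\gamma$, and its Haar probability measure as $dt$. Note that $(\sigma t)^\gamma=t^{\lambda\gamma}$.

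A probability measure $\kappa$ on $\BT$ is \emph{admissible} if it is invariant under $\sigma$ and under translation by $\BT_0$. The second condition says that $\int x^z\,d\kappa=0$ whenever $\ell(z)\ne0$. Set
$$\chi(\kappa)=\inf_{n\ge1}\frac1n\int\log\|B_n\|\,d\kappa .$$

For a function $F$ on $\BT$ and $x\in\BT$, let $F^x(t)=F(xt)$ for $t\in\BT_0$. Let $\wh{F^x}(\gamma)$, for $\gamma\in\Gamma$, be the Fourier coefficients of $F^x$. Thus $B^x$ is a matrix over the group ring $\BC[\Gamma]$. Distinct prefixes of a word have distinct values of $\ell$, so Parseval's identity gives
\begin{equation}\label{parseval}
\int_{\BT_0}\|B_n(xt)\|^2\,dt=\sum_a|\zeta^n(a)|\le C\lambda^n
\end{equation}
for every $x$.

\subsection{The forward and backward shadows}

Let $k$ be the degree of $\lambda$. Then $\Gamma$ is a lattice in the $k$-dimensional space $V=\BQ(\lambda)\otimes\BR$. Letting $j$ run over the complex embeddings of $\BQ(\lambda)$, put
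$$|\gamma|_\infty=\max_j|j(\gamma)|,\qquad |\gamma|_s=\max_{|j(\lambda)|<1}|j(\gamma)| .$$
The second maximum is over a nonempty set, because $\lambda$ is a unit. We have $V=V_s\times V'$, where $V_s\ne0$ is the factor given by the embeddings with $|j(\lambda)|<1$. If $\gamma_s$ is the projection of $\gamma$ to $V_s$, then $|\gamma|_s$ is a norm of $\gamma_s$.

Let $p$ and $p'$ be proper prefixes of $\zeta^n(a)$ and $\zeta^n(b)$. As $n,a,b,p,p'$ vary, define the \emph{forward} and \emph{backward shadows}
$$\Omega_+=\{\ell(p')-\ell(p)\},\qquad \Omega_-=\{\lambda^{-n}(\ell(p')-\ell(p))\}.$$

\begin{lemma}\label{shadow}
There is a constant $C_1$ such that
\begin{enumerate}
\item $|\gamma|_s\le C_1$ for every $\gamma\in\Omega_+$;
\item $|\gamma|_\infty\le C_1(1+|\gamma|_s)$ for every $\gamma\in\Omega_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
A proper prefix of $\zeta^n(a)$ has the form $p=\zeta^{n-1}(p_{n-1})\cdots\zeta(p_1)p_0$, where the $p_i$ come from a fixed finite set of words. Hence $\ell(p)=\sum_{i<n}\lambda^i\ell(p_i)$. Summing a geometric series proves (1). It also shows that $j$ is bounded on $\Omega_-$ whenever $|j(\lambda)|>1$. This proves (2) if no conjugate of $\lambda$ lies on the unit circle.

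Suppose that some conjugate does lie on the unit circle. Its inverse is its complex conjugate, so the minimal polynomial of $\lambda$ is reciprocal. Hence there is an embedding $j_0$ with $j_0(\lambda)=\lambda^{-1}$. The eigenvalue $\lambda^{-1}$ of $M$ is simple, being conjugate to $\lambda$. Therefore $\delta$ is a multiple of $j_0\circ\ell$, and $|\delta(z)|\le C|\ell(z)|_s$ for all $z$. It is now enough to prove that
\begin{equation}\label{floors}
\|z\|\le C(1+|\delta(z)|)\qquad\text{for } z=M^{-n}([p']-[p]).
\end{equation}
We may assume that $n\ge1$.

The left endpoints of the floors $(a,p)$ and $(b,p')$ are at distance at most $\lambda^{-n}(1+|\delta(z)|)$. Every floor has length at least $\lambda^{-n}/C$. So the two floors are joined by a chain of at most $C(1+|\delta(z)|)$ adjacent floors. The vector $z$ is additive along such a chain. It therefore suffices to bound $z$ when $(a,p)$ lies immediately to the left of $(b,p')$.

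Let $y\in(0,1)$ be their common endpoint. By (R1), at least one of the following cases occurs.

\emph{The backward orbit of $y$ contains no cut point of $T^{-1}$.} Then each $T^{-i}$ is a translation near $y$, and $T^{-i}y\in(0,1)$. Take two points close to $y$, one on each side. For as long as we need, they have the same backward itinerary. Their backward orbits visit $J_n$ at the same times, except at a time $i$ with $T^{-i}y=\lambda^{-n}$. At such a time only the left orbit is in $J_n$. There is at most one such time, since $T$ has no periodic points. The words $p$ and $p'$ record the two orbits back to their first visits to $J_n$. Hence $p'=p$, or $p'=\zeta^n(c)p$ for a letter $c$. So $z=0$ or $z=e_c$.

\emph{The forward orbit of $y$ contains no cut point of $T$.} Write $\zeta^n(a)=pq$ and $\zeta^n(b)=p'q'$. The same argument, in forward time, gives $q'=q$ or $q'=q\,\zeta^n(c)$. So $z=e_b-e_a$ or $z=e_b-e_a-e_c$.
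\end{proof}

\subsection{Equality in the Parseval bound}

Throughout this section, $\kappa$ is an admissible measure with $\chi(\kappa)\ge\frac12\log\lambda$. Put $C_2=C_1+1$.

\subsubsection{An invariant density}

\begin{prop}\label{density}
There is a nonzero function $H\in L^1(\kappa)$, with values in the positive semidefinite $d\times d$ matrices, such that for almost every $x$,
\begin{equation}\label{invariance}
H(x)=\lambda^{-1}B(x)\,H(\sigma x)\,B(x)^*
\end{equation}
and $\wh{H^x}(\gamma)=0$ whenever $|\gamma|_s>C_2$.
\end{prop}

\begin{proof}
Let $Y_n=\lambda^{-n}\|B_n\|^2$. By \eqref{parseval} we have $\int Y_n\,d\kappa\le C$, and by assumption $\int\log Y_n\,d\kappa\ge0$. So the negative part of $\log Y_n$ has integral at most $C$. By Markov's inequality, $Y_n\ge e^{-2C}$ on a set of measure at least $1/2$. Thus
\begin{equation}\label{nodecay}
\int\min(1,Y_n)\,d\kappa\ge\tfrac12e^{-2C}\qquad\text{for all }n\ge1.
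\end{equation}

Consider the positive semidefinite matrix measures $\mu_n=\lambda^{-n}B_nB_n^*\,d\kappa$. They have bounded mass. By \eqref{chain}, $\mu_{n+1}$ is the image of $\mu_n$ under the weak-$*$ continuous operator
$$\mu\longmapsto\lambda^{-1}B\,(\sigma^{-1}_*\mu)\,B^*.$$
Let $\mu$ be a weak-$*$ limit of Ces\`aro averages of the $\mu_n$. It is fixed by this operator. Let $H\,d\kappa$ be its absolutely continuous part with respect to $\kappa$. Since $\sigma$ is invertible and preserves $\kappa$, the operator respects the Lebesgue decomposition. This gives \eqref{invariance}.

Along a further subsequence, the Ces\`aro averages of $\min(1,Y_n)$ converge weak-$*$ in $L^\infty(\kappa)$ to a function $Y$. We have $Y\,d\kappa\le\trace\mu$, and so $Y\le\trace H$. By \eqref{nodecay}, $H\ne0$.

It remains to bound the Fourier support. Define a homomorphism $\iota:V_s^*\to\BT_0$ by $\iota(v)^\gamma=e^{2\pi i\langle v,\gamma_s\rangle}$. Choose a Schwartz function $\eta$ on $V_s^*$ whose Fourier transform is $1$ where $|\cdot|_s\le C_1$ and $0$ where $|\cdot|_s\ge C_2$. Define
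$$(\mu*\eta)(A)=\int\!\!\int 1_A(x\,\iota(v))\,\eta(v)\,dv\,d\mu(x).$$
The density of $\mu_n$ is a combination of characters $x^z$ with $\ell(z)\in\Omega_+$. Lemma \ref{shadow}(1) and the $\BT_0$-invariance of $\kappa$ give $\mu_n*\eta=\mu_n$. Hence $\mu*\eta=\mu$.

Let $S$ be a $\kappa$-null Borel set that carries the singular part of $\mu$. Let $S'$ be the set of $x$ such that $\{v:x\,\iota(v)\in S\}$ has positive Lebesgue measure. Then $S'$ is invariant under $\iota(V_s^*)$, and it is $\kappa$-null by Fubini's theorem.

Suppose that $A\subset S\setminus S'$. If $x\in S'$, then $x\,\iota(v)\notin A$ for every $v$. If $x\notin S'$, the same holds for almost every $v$. So $\mu(A)=(\mu*\eta)(A)=0$. It follows that $H\,d\kappa$ is the restriction of $\mu$ to $\BT\setminus S'$.

Restriction to an invariant set commutes with convolution by $\eta$. Thus $H\,d\kappa$ is fixed by this convolution. In terms of Fourier coefficients, $\wh{H^x}(\gamma)=\wh\eta(\gamma_s)\wh{H^x}(\gamma)$ for almost every $x$, as required.
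\end{proof}

\subsubsection{A polynomial relation}

\begin{prop}\label{relation}
For every $x$ in a set of positive $\kappa$-measure, there are a matrix $P\in M_d(\BC[\Gamma])$ and a nonzero $f\in\BC[\Gamma]$ such that $\trace(H^xP)=f$ almost everywhere on $\BT_0$.
\end{prop}

\begin{proof}
We first construct a formal series $G$ with $\trace(H^xG)$ constant, and then truncate it.

Put $g=\trace H$ and $G_n(x)=\lambda^{-n}B_n(\sigma^{-n}x)^*B_n(\sigma^{-n}x)$. Iterating \eqref{invariance} gives $\trace(HG_n)=g\circ\sigma^{-n}$. Taking Fourier coefficients, we get for almost every $x$
\begin{equation}\label{pairing}
\sum_{\gamma'}\trace\Big(\wh{H^x}(\gamma-\gamma')\,\wh{G_n^x}(\gamma')\Big)=\wh{g^{\sigma^{-n}x}}(\lambda^n\gamma).
\end{equation}

The polynomial $G_n^x$ is supported in $\Omega_-$. Its coefficients are bounded independently of $n$ and $x$. Indeed, given a frequency and a prefix $p$ of $\zeta^n(a)$, at most one prefix $p'$ of $\zeta^n(b)$ contributes, so each coefficient of the $(a,b)$ entry is at most $\lambda^{-n}|\zeta^n(a)|$ in modulus. Moreover, only frequencies $\gamma'\in\Omega_-$ with $|\gamma'|_s\le|\gamma|_s+C_2$ contribute to \eqref{pairing}. By Lemma \ref{shadow}(2), these form a finite set independent of $n$.

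Fix $\gamma\ne0$. The elements $\lambda^n\gamma$ are distinct. Approximating $g$ in $L^1(\kappa)$ by trigonometric polynomials shows that the right side of \eqref{pairing} tends to $0$ in $L^1(\kappa)$. By a diagonal argument, there is a sequence $n_i\to\infty$ along which it tends to $0$ almost everywhere, for all $\gamma\ne0$ at once.

Since $g\ge0$ is integrable and nonzero, there is an $\epsilon>0$ such that the set $A=\{x:\epsilon\le\wh{g^x}(0)\le1/\epsilon\}$ has positive measure. The set of $x$ with $\sigma^{-n_i}x\in A$ for infinitely many $i$ has measure at least $\kappa(A)$. For almost every such $x$, we can pass to a subsequence along which $\sigma^{-n_i}x\in A$ and all the coefficients in \eqref{pairing} converge. We obtain a formal series $G=\sum_{\gamma\in\Omega_-}G_\gamma t^\gamma$ and a number $c>0$ with
$$\trace(H^xG)=c .$$
This is an identity of formal series, in which every coefficient is a finite sum.

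Let $R$ be large. The polynomials $f$ supported in $\{|\gamma|_\infty\le R\}$ form a vector space of dimension $\asymp R^k$. We want the coefficients of $fG$ to vanish on the shell
$$2R<|\gamma|_s\le2R+2C_2 .$$
A point of this shell can lie in the support of $fG$ only if it equals $\gamma_1+\gamma_2$, with $|\gamma_1|_\infty\le R$ and $\gamma_2\in\Omega_-$. Then $|\gamma_2|_s\le3R+2C_2$, so Lemma \ref{shadow}(2) gives $|\gamma|_\infty\le CR$. The number of lattice points in the shell with $|\gamma|_\infty\le CR$ is $O(R^{k-1})$, because a bounded neighborhood of this region in $V_s\times V'$ has volume $O(R^{k-1})$. So we are imposing $O(R^{k-1})$ linear conditions on $f$. For large $R$ there is a nonzero solution.

Write $fG=P+Q$, where $P$ is supported in $\{|\gamma|_s\le2R\}$ and $Q$ is supported in $\{|\gamma|_s>2R+2C_2\}$. By Lemma \ref{shadow}(2) again, $P$ is a polynomial. We have
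$$\trace(H^xP)+\trace(H^xQ)=cf .$$
The series $\trace(H^xP)$ and $cf$ are supported in $\{|\gamma|_s\le2R+C_2\}$, while $\trace(H^xQ)$ is supported in the complement of this set. Hence $\trace(H^xP)=cf$ as formal series. Both sides are integrable functions on $\BT_0$, so they agree almost everywhere. Replacing $f$ by $cf$ completes the proof.
\end{proof}

\subsection{Extremal terms}

Let $\Lambda$ be the Novikov field of $\Gamma\subset\BR$. It consists of the formal series $\sum a_\gamma t^\gamma$, with $a_\gamma\in\BC$, that have finitely many nonzero terms below any given real number. It contains the field $\BK$ of fractions of $\BC[\Gamma]$. For $a\in\Lambda$, let $\lead(a)$ be the coefficient of the lowest term of $a$, with $\lead(0)=0$. This function is multiplicative.

Let $\rho$ be the automorphism of $\Lambda$ defined by $t^\gamma\mapsto t^{\lambda\gamma}$. It preserves $\lead$, and on $\BK$ it is composition with $\sigma$. A \emph{unit monomial} is an element $ct^\gamma$ with $|c|=1$. A \emph{monomial matrix} is a permutation matrix whose nonzero entries have been replaced by unit monomials.

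\subsubsection{A basis given by the discontinuities}
Put $\wt B^x(t)=B(x^{-1}t^{-1})$. This is a matrix over $\BC[\Gamma]$, and on $\BT_0$ we have $(B^x)^*=(\wt B^x)^{\mathsf T}$.

\begin{lemma}\label{basis}
For every $x\in\BT$ there are matrices $F^x,\wt F^x\in GL_d(\Lambda)$ and monomial matrices $D^x,\wt D^x$ such that
$$B^x\rho(F^{\sigma x})=F^xD^x,\qquad \wt B^x\rho(\wt F^{\sigma x})=\wt F^x\wt D^x .$$
The coefficients of $F^x$ and $\wt F^x$ depend continuously on $x$.
\end{lemma}

\begin{proof}
Number the intervals from left to right, and let $\beta_i$ be the cut point between $I_i$ and $I_{i+1}$. For a right-infinite word $u$, put
$$c_u^x=\sum_{u=pbq}x^{[p]}t^{\ell(p)}e_b\in\Lambda^d.$$
As in \eqref{chain}, we have $c^x_{\zeta(u)}=B^x\rho(c_u^{\sigma x})$. Let $u(y^\pm)$ be the one-sided limits of the itinerary at $y$. They also satisfy \eqref{selfsim}.

Let $F^x$ be the matrix with columns
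$$v_0^x=c^x_{u(0)},\qquad v_i^x=c^x_{u(\beta_i^+)}-c^x_{u(\beta_i^-)}\quad(1\le i<d).$$
All exponents of $t$ here are nonnegative. The constant terms of the columns are $e_1$ and the vectors $e_{i+1}-e_i$, which form a basis of $\BC^d$. So $F^x$ is invertible.

Since $\zeta$ fixes $u(0)$, we have $B^x\rho(v_0^{\sigma x})=v_0^x$. For $i\ge1$,
$$B^x\rho(v_i^{\sigma x})=c^x_{u((\beta_i/\lambda)^+)}-c^x_{u((\beta_i/\lambda)^-)} .$$
This vector is nonzero because $B^x$ is invertible. So the two itineraries differ. Let $w$ be their longest common prefix. As long as the letters agree, the two one-sided orbits are moved by the same translations. After $|w|$ steps they are therefore at the two sides of a single point. Their next letters differ, so this point is a cut point $\beta_{i'}$. The terms coming from $w$ cancel, and we get
$$B^x\rho(v_i^{\sigma x})=x^{[w]}t^{\ell(w)}\,v_{i'}^x .$$
The map $i\mapsto i'$ is injective, since $B^x\rho(F^{\sigma x})$ is invertible. This proves the first identity.

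For the second, consider $T^{-1}$, with the interval $T(I_a)$ labeled $a$. It satisfies \eqref{selfsim} for the substitution $\check\zeta$ obtained by reversing each word $\zeta(a)$. Let $\check B$ be the matrix of $\check\zeta$, and let $\Delta(x)$ be the diagonal matrix with entries $x^{e_a}$. If $\zeta(a)=pbq$, then $[q]=Me_a-[p]-e_b$. Hence
$$\check B(x)=\Delta(x)^{-1}B(x^{-1})\,\Delta(\sigma x).$$
In particular $\check B$ is invertible. The preceding argument, applied to $T^{-1}$, gives $\check B^x\rho(\check F^{\sigma x})=\check F^x\check D^x$ with $\check D^x$ monomial. Take $\wt F^x=\Delta^x\check F^x$ and $\wt D^x=\check D^x$.
\end{proof}

\subsubsection{There are no polynomial relations}
We regard elements of $\BK$ as functions defined almost everywhere on $\BT_0$.

\begin{prop}\label{norelation}
Let $\kappa$ be admissible, and let $H\in L^1(\kappa)$ satisfy \eqref{invariance}. For almost every $x$ the following holds: if $P\in M_d(\BK)$ and $\trace(H^xP)\in\BK$, then $\trace(H^xP)=0$.
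\end{prop}

\begin{proof}
Let $N_x$ be the $\BK$-vector space of all $P\in M_d(\BK)$ with $\trace(H^xP)\in\BK$. Let $\Phi_x:N_x\to\BK$ be the linear functional $P\mapsto\trace(H^xP)$. We must show that $\Phi_x=0$ for almost every $x$.

Define a semilinear bijection $P\mapsto P'$ of $M_d(\BK)$ by
$$\rho(P')=\lambda^{-1}(\wt B^x)^{\mathsf T}PB^x .$$
For almost every $x$, equation \eqref{invariance} gives $\trace(H^xP)=\trace(H^{\sigma x}P')\circ\sigma$. So the bijection carries $N_x$ onto $N_{\sigma x}$, and
\begin{equation}\label{functional}
\Phi_x(P)=\rho\big(\Phi_{\sigma x}(P')\big).
\end{equation}
Extend scalars from $\BK$ to $\Lambda$, keeping the same notation. Then $N_x$ becomes a subspace of $M_d(\Lambda)$, and \eqref{functional} continues to hold.

The $d^2$ entries $X^x_m(P)$ of the matrix $X^x(P)=(\wt F^x)^{\mathsf T}PF^x$ form a system of linear coordinates on $M_d(\Lambda)$. By Lemma \ref{basis},
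$$\rho\big(X^{\sigma x}(P')\big)=\lambda^{-1}(\wt D^x)^{\mathsf T}X^x(P)\,D^x .$$
In other words, there are a permutation $\pi$ of the indices and unit monomials $u_m$ such that
\begin{equation}\label{coordinates}
\rho\big(X_m^{\sigma x}(P')\big)=\lambda^{-1}u_m\,X^x_{\pi(m)}(P).
\end{equation}

Consider the sets $\mathcal I$ of indices for which the $X^x_m$, $m\in\mathcal I$, restrict to a basis of the dual of $N_x$. For each of them there is a unique expression $\Phi_x=\sum_{m\in\mathcal I}a_{\mathcal I,m}X_m^x$ on $N_x$. Define
$$\theta(x)=\max_{\mathcal I,m}|\lead(a_{\mathcal I,m})|,$$
with $\theta(x)=0$ if $N_x=0$. This number is finite, and it vanishes exactly when $\Phi_x=0$.

By \eqref{functional} and \eqref{coordinates}, an expression $\Phi_{\sigma x}=\sum a_mX_m^{\sigma x}$ corresponds to the expression $\Phi_x=\sum\lambda^{-1}u_m\rho(a_m)X^x_{\pi(m)}$. This correspondence is bijective. Therefore
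\begin{equation}\label{growth}
\theta(\sigma x)=\lambda\,\theta(x)\qquad\text{for almost every }x.
\end{equation}

We check that $\theta$ is measurable. Fix a finite set $S\subset\Gamma$. The pairs $(P,f)$ supported in $S$ with $\trace(H^xP)=f$ are the solutions of a countable system of linear equations in finitely many unknowns. The coefficients of this system are measurable in $x$, so Gaussian elimination gives a measurable basis of solutions. As $S$ varies, we get a countable measurable family that spans $N_x$, together with the values of $\Phi_x$ on it. Select a basis of $N_x$ from this family, in order. Cramer's rule expresses each $a_{\mathcal I,m}$ as a ratio of two series with measurable coefficients. So its leading coefficient is measurable.

Since $\sigma$ preserves the probability measure $\kappa$, equation \eqref{growth} and Poincar\'e recurrence show that $\theta=0$ almost everywhere.
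\end{proof}

\subsection{Proof of Theorem \ref{thmlyap}}
Suppose that $\kappa$ is admissible and $\chi(\kappa)\ge\frac12\log\lambda$. Let $H$ be given by Proposition \ref{density}. By Proposition \ref{relation}, for a set of $x$ of positive measure there is a polynomial matrix $P$ for which $\trace(H^xP)$ is a nonzero polynomial. This contradicts Proposition \ref{norelation}. \qed

\subsection{From exponents to spectral measures}

\subsubsection{A uniform estimate}
For $z\in\BZ^d$, put $A_{n,z}(x)=\frac1n\sum_{i<n}(\sigma^ix)^z$.

\begin{lemma}\label{uniform}
There are an $\epsilon\in(0,1)$ and a finite set $Z\subset\BZ^d\setminus\ker\ell$ with the following property. If $n\ge1/\epsilon$ and $|A_{n,z}(x)|\le\epsilon$ for all $z\in Z$, then $\|B_n(x)\|\le\lambda^{n/2}e^{-\epsilon n}$.
\end{lemma}

\begin{proof}
If not, there are points $x_m$ and integers $n_m\to\infty$ such that $A_{n_m,z}(x_m)\to0$ for every $z\notin\ker\ell$, and
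$$\liminf_m\frac1{n_m}\log\|B_{n_m}(x_m)\|\ge\tfrac12\log\lambda .$$
Any limit $\kappa$ of the measures $\frac1{n_m}\sum_{i<n_m}\delta_{\sigma^ix_m}$ is admissible. Fix $N$. Cut the product $B_n$ into blocks of length $N$ in each of the $N$ possible ways, and average. This gives
$$\log\|B_n(x)\|\le\frac1N\sum_{i<n}\log\|B_N(\sigma^ix)\|+O_N(1).$$
The function $\log\|B_N\|$ is continuous, so $\frac1N\int\log\|B_N\|\,d\kappa\ge\frac12\log\lambda$. As $N$ is arbitrary, this contradicts Theorem \ref{thmlyap}.
\end{proof}

\subsubsection{The exceptional frequencies}
Regard a roof $r$ as a linear map $\BZ^d\to\BR$. For $\omega\in\BR$, define $x_\omega\in\BT$ by $x_\omega^z=e^{-2\pi i\omega r(z)}$. With $\epsilon$ and $Z$ as in Lemma \ref{uniform}, let
$$E_n=\{\omega:|A_{n,z}(x_\omega)|>\epsilon\text{ for some }z\in Z\},\qquad E(r)=\limsup_nE_n .$$

\begin{lemma}\label{dimension}
There is an $\alpha<1$, independent of $r$, such that $E(r)$ has Hausdorff dimension at most $\alpha$.
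\end{lemma}

\begin{proof}
Fix a bounded interval $I$. We first recall an estimate for lacunary sums. Let $b_1,\ldots,b_m$ be real numbers with $|b_1|\ge1$ and $|b_{i+1}|\ge4|b_i|$. Let $0<\xi\le1$ and $\varphi\in\BR$. Then
\begin{equation}\label{lacunary}
\operatorname{Leb}\Big\{\omega\in I:\sum_i\cos(2\pi b_i\omega+\varphi)\ge\xi m\Big\}\le C_I\,e^{-\xi^2m/4}.
\end{equation}
To see this, choose an integrable function $W\ge1_I$ whose Fourier transform is supported in $[-\frac12,\frac12]$. Every nonempty signed sum of distinct $b_i$ has modulus at least $2/3$. Hence
$$\int W(\omega)\prod_i\Big(1+\frac\xi2\cos(2\pi b_i\omega+\varphi)\Big)\,d\omega=\int W(\omega)\,d\omega .$$
Now \eqref{lacunary} follows from Markov's inequality and the bound $e^u\le(1+u)e^{u^2}$ for $|u|\le\frac12$.

Fix $z\in Z$ and put $a_i=r(M^iz)$, so that $A_{n,z}(x_\omega)$ is the average of the numbers $e^{-2\pi\sqrt{-1}\,\omega a_i}$ for $i<n$. By the Perron--Frobenius theorem, $a_i/\lambda^i$ tends to a positive multiple of $\ell(z)\ne0$. Choose $N$ with $\lambda^N>4$. After we discard finitely many terms, the sequence $a_i$ splits into $N$ subsequences of the kind considered above.

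If $n$ is large and $|A_{n,z}(x_\omega)|\ge\epsilon/2$, then the average over one of these subsequences has modulus at least $\epsilon/3$. Its real or imaginary part is then at least $\epsilon/5$ in modulus. So \eqref{lacunary} gives
$$\operatorname{Leb}\{\omega\in I:|A_{n,z}(x_\omega)|\ge\epsilon/2\}\le Ce^{-cn},$$
where $C$ may depend on $I$ and $r$, but $c>0$ depends only on $\epsilon$ and $\lambda$. We may take $c<\log\lambda$.

The derivative of $A_{n,z}(x_\omega)$ in $\omega$ is $O(\lambda^n/n)$. Divide $I$ into equal intervals of length $\asymp\lambda^{-n}$. For large $n$, if one of them meets $E_n$, then $|A_{n,z}(x_\omega)|\ge\epsilon/2$ on all of it, for some $z\in Z$. Hence $E_n\cap I$ is covered by $O(\lambda^ne^{-cn})$ of these intervals. It follows that $E(r)$ has dimension at most $\alpha=1-c/\log\lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{thmmain}}
The phase space of $h^r$ is $\{(y,\tau):y\in I_a,\ 0\le\tau<r_a\}$. Consider first a function of the form $f(y,\tau)=\psi_a(\tau)$ for $y\in I_a$, where the $\psi_a$ are bounded and measurable. We claim that $\nu_f$ is carried by $E(r)$. Put
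$$S_L(\omega)=\int_0^Le^{-2\pi i\omega\tau}\,f\circ h^r_\tau\,d\tau .$$

An orbit segment of length $L$ consists of at most two partial passes from base to roof, together with a sequence of complete passes. The complete passes spell a word $w$ of length at most $CL$. Up to a common factor of modulus one, they contribute
$$\sum_{w=pbq}e^{-2\pi i\omega r(p)}\,\wh{\psi_b}(\omega)$$
to the integral. So $|S_L(\omega)|\le C(1+\|c_w(x_\omega)\|)$.

Cut the itinerary $w$ at the visits to $J_1$. This writes $w=q\,\zeta(w')\,p$, where $p$ and $q$ have bounded length and $w'$ is again an itinerary. Repeating this expresses $w$ as a concatenation of words $\zeta^j(b)$. Each exponent $j$ occurs a bounded number of times, and satisfies $\lambda^j\le CL$. Since $c_{w_1w_2}(x)=c_{w_1}(x)+x^{[w_1]}c_{w_2}(x)$, we conclude that for $L\ge1$,
$$\|S_L(\omega)\|_\infty\le C\sum_{\lambda^j\le CL}\|B_j(x_\omega)\| .$$

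Suppose that $\omega\notin E(r)$. By Lemma \ref{uniform}, $\|B_j(x_\omega)\|=o(\lambda^{j/2})$. Hence $\|S_L(\omega)\|_2^2=o(L)$. On the other hand, the spectral theorem gives
$$\|S_L(\omega)\|_2^2=\int\frac{\sin^2\pi L(\omega'-\omega)}{\pi^2(\omega'-\omega)^2}\,d\nu_f(\omega')\ge\frac{4L^2}{\pi^2}\,\nu_f\Big(\Big[\omega-\frac1{2L},\,\omega+\frac1{2L}\Big]\Big).$$
So the symmetric derivative of $\nu_f$ with respect to Lebesgue measure vanishes at $\omega$. The set where this derivative vanishes is $\nu_f$-null \cite[Lemma 2.13]{Mat}. This proves the claim.

Finally, we may use $J_m$ as the base of the flow. After rescaling, this identifies $h^r$ with the special flow over $T$ with roof $r\circ M^m$. The claim then applies to every bounded function that depends only on the tower of level $m$ and on the height in it. The spectral measure of such a function is carried by $E(r\circ M^m)$. As $m$ varies these functions are dense in $L^2$, because the lengths of the floors tend to $0$.

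The functions whose spectral measure is carried by the Borel set
$$E=\bigcup_{m\ge0}E(r\circ M^m)$$
form a closed subspace, which is therefore all of $L^2$. By Lemma \ref{dimension}, $E$ has Hausdorff dimension at most $\alpha$. \qed

\begin{thebibliography}{99}

\bibitem{AF} A. Avila and G. Forni, \emph{Weak mixing for interval exchange transformations and translation flows}, Ann. of Math. \textbf{165} (2007).

\bibitem{BFGR} M. Baake, N. P. Frank, U. Grimm and E. A. Robinson, \emph{Geometric properties of a binary non-Pisot inflation and absence of absolutely continuous diffraction}, Studia Math. \textbf{247} (2019).

\bibitem{BGM} M. Baake, F. G\"ahler and N. Ma\~nibo, \emph{Renormalisation of pair correlation measures for primitive inflation rules and absence of absolutely continuous diffraction}, Comm. Math. Phys. \textbf{370} (2019).

\bibitem{BeS} A. Berlinkov and B. Solomyak, \emph{Singular substitutions of constant length}, Ergodic Theory Dynam. Systems \textbf{39} (2019).

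\bibitem{BS1} A. I. Bufetov and B. Solomyak, \emph{A spectral cocycle for substitution systems and translation flows}, J. Anal. Math. \textbf{141} (2020).

\bibitem{BS2} A. I. Bufetov and B. Solomyak, \emph{On substitution automorphisms with pure singular spectrum}, Math. Z. \textbf{301} (2022).

\bibitem{FH} S. Ferenczi and P. Hubert, \emph{Rigidity of square-tiled interval exchange transformations}, J. Mod. Dyn. \textbf{14} (2019).

\bibitem{Forelli} F. Forelli, \emph{Analytic and quasi-invariant measures}, Acta Math. \textbf{118} (1967).

\bibitem{Forni} G. Forni, \emph{Twisted translation flows and effective weak mixing}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem{Had} A. Hadari, \emph{Every infinite order mapping class has an infinite order action on the homology of some finite cover}, arXiv preprint (2015).

\bibitem{Katok} A. Katok, \emph{Interval exchange transformations and some special flows are not mixing}, Israel J. Math. \textbf{35} (1980).

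\bibitem{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{Que} M. Queff\'elec, \emph{Substitution dynamical systems: spectral analysis}, 2nd ed., Lecture Notes in Math. \textbf{1294}, Springer, 2010.

\bibitem{RS} H. Rajabzadeh and P. Safaee, \emph{Twisted cocycle for interval exchange transformations: invariant structures and Lyapunov spectrum}, arXiv preprint (2025).

\bibitem{SU} Ya. G. Sinai and C. Ulcigrai, \emph{Weak mixing in interval exchange transformations of periodic type}, Lett. Math. Phys. \textbf{74} (2005).

\bibitem{Sol} B. Solomyak, \emph{Dynamics of self-similar tilings}, Ergodic Theory Dynam. Systems \textbf{17} (1997).

\bibitem{Veech1} W. A. Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. \textbf{115} (1982).

\bibitem{Veech2} W. A. Veech, \emph{The metric theory of interval exchange transformations I. Generic spectral properties}, Amer. J. Math. \textbf{106} (1984).

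\bibitem{Yoc} J.-C. Yoccoz, \emph{Interval exchange maps and translation surfaces}, in Homogeneous flows, moduli spaces and arithmetic, Clay Math. Proc. \textbf{10} (2010).

\end{thebibliography}

\end{document}
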